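# Balancing All Steiner Trees in One Spanning Tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time algorithm that finds, in any rooted graph, one spanning tree approximating every Steiner tree that contains the root. For every set of terminals, the subtree joining them to the root weighs at most $\log^{2+o(1)}n$ times the optimum. Distances from the root grow by a factor of only $1+o(1)$.

The best published ratio for such *universal Steiner trees* is $O(\log^7 n)$. Up to the $o(1)$ in the exponent, our ratio matches the $O(\log^2 n)$ bound known since 2006 for complete metric graphs. The same tree achieves our ratio for single-sink network design with any demands and any concave cost function.

## 1 Introduction

A *Steiner tree* for a set of terminals in a rooted, edge-weighted graph is a tree joining the terminals to the root. The lightest one is a shortest path when there is one terminal, and a minimum spanning tree when every vertex is a terminal. Khuller, Raghavachari and Young [16] showed that one spanning tree, which they call a LAST, can be nearly optimal in both extreme cases.

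Most uses of a network lie between the extremes. Suppose a server at the root broadcasts to a set of clients that changes from message to message, and each site stores one pointer toward the server. Each message costs the weight of the subtree that its clients span. We would like this to be nearly optimal for every set of clients.

A LAST need not have this property. In the $\sqrt n\times\sqrt n$ grid rooted at a bottom corner, the bottom row and all the columns form both a minimum spanning tree and a shortest-path tree. This tree uses $n-1$ edges to reach the top row, where $2\sqrt n$ suffice.

Let $G=(V,E)$ be a connected graph with $n$ vertices, non-negative edge weights $w$, and root $r$. For $X\subseteq V$, let $\mathrm{OPT}(X)$ be the minimum weight of a Steiner tree for $X$. For a spanning tree $T$, let $T[X]$ be the union of the paths in $T$ from $X$ to $r$.

**Definition 1.** A spanning tree $T$ of $G$ is *$(\alpha,\beta)$-universal* if it meets two requirements.

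- (Distance) Each vertex is at most $\alpha$ times as far from $r$ in $T$ as in $G$.
- (Weight) For every $X\subseteq V$, $\;w(T[X])\le\beta\cdot\mathrm{OPT}(X)$.

The weight requirement alone defines a universal Steiner tree of ratio $\beta$. Imposing it only for $X=V$ gives the definition of an $(\alpha,\beta)$-LAST.

**Theorem 1 (Sections 3 and 4).** *Every rooted graph has an $(\alpha,\beta)$-universal spanning tree with*
$$\alpha=1+O\big(2^{-(\log\log n)^{1/3}}\big),\qquad \beta=\log^2 n\cdot 2^{O((\log\log n)^{2/3})}.$$
*An algorithm running in expected polynomial time finds such a tree with probability at least $1-1/n$.*

The guarantee extends to costs that depend on the traffic. Suppose each vertex sends some amount of flow to the root, and an edge $e$ carrying flow $z$ costs $w(e)F(z)$.

**Theorem 2 (Section 5).** *For all demands and every non-decreasing concave $F$ with $F(0)=0$, routing along the tree of Theorem 1 costs at most $\log^{2+o(1)}n$ times the optimum.*

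The tree depends on neither the demands nor $F$. The constants in both theorems are very large, and we have not tried to reduce them.

## 2 Related Work

Trees that are both shallow and light go back to Awerbuch, Baratz and Peleg [2]. The optimal trade-off was found in [16]. Goel and Estrin [10] and Goel and Post [11] found trees that are good for all concave costs, provided the demands are known.

Jia, Lin, Noubir, Rajaraman and Sundaram [15] introduced universal Steiner trees. A ratio of $\Omega(\log n)$ is necessary [15, 4]. Gupta, Hajiaghayi and Räcke [12] obtained $O(\log^2 n)$ for complete metric graphs. They also obtained this ratio for oblivious network design, in which the routes need not form a tree.

General graphs are harder, because two routes that meet must continue together. Busch, Dutta, Radhakrishnan, Rajaraman and Srinivasagopalan [6] obtained ratio $2^{O(\sqrt{\log n})}$. Busch, Chen, Filtser, Hathcock, Hershkowitz and Rajaraman [5] improved this to $O(\log^7 n)$. Both papers convert a hierarchy of partitions into a tree. Our algorithm uses no such hierarchy.

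Low-stretch spanning trees [1, 14] preserve each distance in expectation. This does not cover terminals chosen after the tree is known. Our method is nevertheless related to that work. Abraham and Neiman [1] lower the weights of selected paths. Dorkofikis, Haeupler, Probst Gutenberg, Roeyskoe, Sulser and Zöcklein [7] recently showed that a shortest-path tree for randomly perturbed weights has polylogarithmic expected stretch.

We borrow three other ideas.

- Lemma 4.2 uses the random shifts of Miller, Peng and Xu [17], combined with the local lemma as in Filtser [9]. The same shifts underlie the dangling nets of [5].
- Section 4.3 follows the cluster-and-interconnect pattern of the spanners of Elkin and Peleg [8] and Ben-Levy and Parter [3]. Those constructions bound the total size, whereas we need a bound inside every ball.
- Lemma 3.7 is in the spirit of the isolation lemma [19].

## 3 The Algorithm

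The algorithm changes the edge weights and returns a shortest-path tree for the new weights. At each distance scale it builds a system of *roads*. The roads of each scale are made much cheaper than those of finer scales, so that shortest paths must use them. The roads are then cut into short *cells*, and each cell receives a random discount. Nearby vertices are drawn to the same lucky cells, so their paths soon merge.

Two properties of the roads make this work. First, they are sparse in every ball, so no path can collect the largest discount on most of its cells. Second, they serve travel in all directions, so they can be fixed before any discount is drawn. A random choice may reroute many paths, but it moves no road, and the choices at different scales stay independent.

### 3.1 Roads and routes.

Contract the edges of weight zero, keep only the lightest among parallel edges, and scale so that every weight is at least 4. We use $n$ only as an upper bound on the number of vertices.

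Regard each edge as a line segment whose length is its weight. A *point* is any point of an edge. Write $d$ for distance, $B(y,u)$ for the closed ball of radius $u$ about $y$, and $\rho(y)=d(r,y)$.

A shortest-path tree is $(1,n)$-universal, so we assume throughout that $n$ is sufficiently large. Logarithms are to base 2. Set
$$D=\lceil\log n\rceil,\qquad m=\lceil(\log D)^{1/3}\rceil,\qquad \lambda=2^m,\qquad \Lambda=2^{m^2},$$
$$\kappa=\lambda^3,\qquad k=2m,\qquad L=\lceil\log n/\log\Lambda\rceil,\qquad \eta=\Lambda^{-7},\qquad \theta=\frac1{D\Lambda^{26}}.$$
Every fixed power of $m$ is $o(\lambda)$, every fixed power of $\lambda$ is $o(\Lambda)$, and every fixed power of $\Lambda$ is $o(D)$. Also $L\le D$ and
$$\kappa^k=\Lambda^6,\qquad \Lambda^{-k}\le D^{-2}\le\theta\Lambda^{-13}.\tag{1}$$

A *road* is a shortest path between two points. A finite family of roads is *$\tau$-sparse* if, for every $u\ge0$, every ball of radius $u$ meets at most $\lambda\,8^{u/\tau}$ of them.

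A *route* is a sequence of *rides* and *jumps*, each starting where the last one ended. A ride follows a road of the family. A jump moves between any two points. The *price* of a jump of length $\ell$ is $\max(\ell,\tau)$, and the price of a route is the total price of its jumps.

The following lemma is proved in Section 4.

**Lemma 3.1.** *Let $P$ be a set of at most $n^4$ points, let $R>0$, and let $\tau=\theta R$. The following $\tau$-sparse families of roads can be found in expected polynomial time.*

*(a) A family lying within distance $\lambda^2R$ of $P$, in which any two points of $P$ at distance at most $R$ are joined by a route of ride length at most $\lambda^2R$ and price at most $\eta R$.*

*(b) If $P$ lies in the annulus $\{R\le\rho\le2R\}$, a family in that annulus giving each $p\in P$ a route to a point with $\rho=R$. The route stays in the annulus, has ride length at most $\rho(p)-R+\eta R$, and has price at most $\eta R$.*

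### 3.2 The algorithm as a change of weights.

Let $a$ range over the powers of two from $1/2$ to the maximum of $\rho$.

- For $1\le j\le L$, let $H_{a,j}$ be the family of Lemma 3.1(a), with $R=a\Lambda^{-j}$ and $P$ an $\eta R$-dense subset of $\{a/2\le\rho\le3a\}$.
- For $a\ge1$, let $H_{a,0}$ be the family of Lemma 3.1(b), with $R=a$ and $P$ an $\eta a$-dense subset of $\{a\le\rho\le2a\}$.

Each edge meets such an annulus in at most two intervals of length at most $3a$. Since $R\ge a/(n\Lambda)$, we can take $|P|\le n^4$. All roads and routes of $H_{a,j}$ lie in $\{a/4\le\rho\le4a\}$.

The *level* of a point is the least $j$ such that it lies on a road of some $H_{a,j}$. A point on no road has level $L+1$.

For each $i=1,\dots,L$ we define the *$i$-cells*. Cut every road of every $H_{a,j}$ with $i-k\le j\le i$ into pieces of length $\theta a\Lambda^{-i}$, the last piece possibly being shorter. Assign each point with $\rho>1$ and level $j\in[i-k,i]$ to the first piece, in a fixed order, that contains it and comes from some $H_{a,j}$. An $i$-cell is the set of points assigned to one piece.

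Each cell $c$ draws an independent variable $\xi_c\in\{0,\dots,\lambda\}$ with $\Pr[\xi_c\ge t]=2^{-t}$ for $0\le t\le\lambda$. The cell is *saturated* if $\xi_c=\lambda$. Put $\varepsilon_i=\kappa^{i-k}/\lambda^3$. The *rate* of a point $y$ of level $j$ is
$$\varphi(y)=\kappa^j+\sum_{i=1}^{L}\ \sum_{i\text{-cells }c\,\ni\,y}\varepsilon_i(\lambda-\xi_c),$$
except that $\varphi(y)=1$ if $\rho(y)\le1$. The sum has at most $k+1\le\lambda$ terms, each at most $\kappa^j/\lambda^2$. Hence for every outcome and every $y$ with $\rho(y)>1$,
$$\kappa^j\le\varphi(y)\le(1+1/\lambda)\kappa^j.\tag{2}$$
The *cost* of a path is the integral of $\varphi$ along it. Let $d'$ denote distance measured by cost. *Length* always refers to the original weights.

> UNIVERSAL-TREE$(G,r)$
> 1. Build the families $H_{a,j}$ and cut them into cells.
> 2. For each cell $c$, draw $\xi_c$.
> 3. For each edge $e$, let $w'(e)$ be its cost.
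> 4. Return a shortest-path tree $T$ rooted at $r$ for the weights $w'$.

The number of values of $a$ is polynomial in the input size, so the expected running time is polynomial.

### 3.3 Analysis of the distances.

The lemmas of this subsection hold for every outcome of $\xi$.

**Lemma 3.2.** *If $i\ge1$ and the points $u,v$ satisfy $d(u,v)\le\rho(u)/4$, then*
$$d'(u,v)\le6\lambda^2\kappa^i\big(d(u,v)+\Lambda^{-i}\rho(u)\big).$$

*Proof.* We use downward induction on $i$. If $i>L$, all rates are at most $2\kappa^i$. If $\rho(u)<1/2$, the rate is 1 along a shortest path from $u$ to $v$. In both cases the bound is immediate.

Otherwise choose $a$ with $a\le\rho(u)<2a$, and let $R=a\Lambda^{-i}$. Cut a shortest path from $u$ to $v$ into $q\le2d(u,v)/R+1$ parts of length at most $R/2$. Replace each endpoint of a part by a point within $\eta R$ of it in the dense set used for $H_{a,i}$. Consecutive points are then within $R$ of each other. Lemma 3.1(a), with one more jump at each end, gives a route from $u$ to $v$ of ride length at most $q\lambda^2R$ and price at most $3q\eta R$.

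The rides have rate at most $2\kappa^i$. A jump has length at most $\eta R$ and starts at a point $u'$ with $a/4\le\rho(u')\le4a$. By (1), $\Lambda^{-i-k}\rho(u')\le\theta R$. By the induction hypothesis for $i+k$, the jump can be replaced by a path costing at most $12\lambda^2\kappa^{i+k}$ times its price. Therefore
$$d'(u,v)\le qR\lambda^2\kappa^i(2+36\eta\kappa^k)\le3qR\lambda^2\kappa^i.$$
Finally, $qR\le2\big(d(u,v)+\Lambda^{-i}\rho(u)\big)$. ∎

**Lemma 3.3.** *The path in $T$ from any vertex $y$ to $r$ has length at most $(1+3/\lambda)\rho(y)$.*

*Proof.* Let $z$ be a point with $a<\rho(z)\le2a$, where $a\ge1$ is a power of two. Jump to the dense set used for $H_{a,0}$, and follow the route of Lemma 3.1(b) to a point with $\rho=a$.

The rides have length at most $\rho(z)-a+2\eta a$ and rate at most $1+1/\lambda$. The price is at most $2\eta a$, so by Lemma 3.2 with $i=k$ the jumps cost at most $24\lambda^2\kappa^k\eta a=24\lambda^2a/\Lambda$. The total cost is thus at most $(1+1/\lambda)(\rho(z)-a)+a/\lambda$.

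Start at $y$, repeat this until $\rho=1$, and finish at rate 1. The values of $a$ used sum to less than $2\rho(y)$. Hence $d'(y,r)\le(1+3/\lambda)\rho(y)$. Since $\varphi\ge1$, the length of the tree path is at most its cost. ∎

### 3.4 Analysis of the discounts.

For a vertex $x\ne r$ and $0\le i\le L$, define
$$W_i(x)=\Lambda^{-i}\rho(x),\qquad \tau_i(x)=\theta W_i(x),\qquad \sigma_i(x)=\Lambda^{-13}\tau_i(x).$$
A cell is *near* $x$ if it contains a point with $\rho(x)/2\le\rho\le2\rho(x)$.

**Lemma 3.4.** *Let $\tau=\tau_i(x)$.*

*(a) Each $i$-cell near $x$ lies on a path of length at most $8\tau$.*

*(b) A ball of radius $u$ meets at most $\lambda^2\,2^{32u/\tau}$ of the $i$-cells near $x$.*

*(c) The points of level $i$ in $B(x,4\tau)$ have total length $O(\lambda\tau)$.*

*Proof.* Only the at most seven values of $a$ in $[\rho(x)/8,\,8\rho(x)]$ matter. This gives (a).

For such $a$ and $j\le i$, the family $H_{a,j}$ is $(\tau/8)$-sparse. A road is a shortest path, so its intersection with a ball of radius $u$ lies in a subpath of length at most $2u$. This gives (c).

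That subpath meets at most $16u/\tau+3\le3\cdot2^{8u/\tau}$ pieces. The count in (b) is therefore at most $7(k+1)\cdot\lambda2^{24u/\tau}\cdot3\cdot2^{8u/\tau}\le\lambda^2\,2^{32u/\tau}$. ∎

Sparsity prevents any path from being too lucky.

**Lemma 3.5.** *Fix a vertex $y\ne r$ and $1\le i\le L$. With probability at least $1-n^{-3}$, every simple path of length $W_i(y)$ starting at $y$ has length at most $W_i(y)/8$ in saturated $i$-cells.*

*Proof.* Let $\tau=\tau_i(y)$ and $q=1/(64\theta)$, which is an integer. The path has length $64q\tau$. By Lemma 3.4(a), it suffices to show that no such path meets $q$ saturated $i$-cells.

Suppose a path meets distinct $i$-cells $c_1,\dots,c_q$ at points $z_1,\dots,z_q$, in this order, and put $z_0=y$. Let $h_j$ be the length of the path from $z_{j-1}$ to $z_j$, divided by $\tau$ and rounded down. Since $\sum h_j\le64q$, there are at most $2^{65q}$ possible sequences $(h_j)$.

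The cell $c_j$ meets the ball of radius $(h_j+9)\tau$ about a fixed point of $c_{j-1}$, or about $y$ if $j=1$. By Lemma 3.4(b), the number of possible sequences of cells is at most
$$2^{65q}\lambda^{2q}2^{32(64q+9q)}\le2^{\lambda q/2}.$$
Each sequence is entirely saturated with probability $2^{-\lambda q}$. Since $q\ge3D$, a union bound finishes the proof. ∎

For $1\le i\le L$, the *$i$-window* of $y$ is the initial part, of length $W_i(y)$, of the path in $T$ from $y$ to $r$. It is a cheapest path between its ends, so by Lemma 3.2 it costs at most $12\lambda^2\kappa^iW_i(y)$. Points of level greater than $i$ have rate at least $\lambda^3\kappa^i$, so they make up at most a quarter of its length.

Call the window *noisy* if at least half of it lies in $i$-cells, and *quiet* otherwise. At least a quarter of a quiet window has level less than $i-k$.

Fix a vertex $x\ne r$. An $i$-cell $c$ is *critical* for $x$ if it meets $B(x,2W_i(x))$, it is not saturated, and increasing $\xi_c$ by one would decrease $d'(x,r)$ by at least
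$$\gamma_i=\varepsilon_i\tau_i(x)/(2\lambda^3).$$
Let $N_i(x)$ be the number of critical $i$-cells. The next two lemmas show that noisy windows starting near $x$ must use critical cells, and that there are few of these.

**Lemma 3.6.** *Suppose the event of Lemma 3.5 holds for $y$ and $i$, the $i$-window of $y$ is noisy, and $d(x,y)\le\sigma_i(y)$. Then at least a quarter of the window lies in $i$-cells that are critical for $x$.*

*Proof.* Let $W=W_i(y)$ and $\tau=\tau_i(y)$. The window is covered by $W/\tau$ balls of radius $\tau$. By Lemma 3.4(b), it meets at most $\lambda^3W/(8\tau)$ of the $i$-cells. So the cells in which it has length less than $\tau/\lambda^3$ account for at most $W/8$. Saturated cells account for at most $W/8$ more. At least $W/4$ therefore lies in unsaturated $i$-cells that each contain length at least $\tau/\lambda^3$ of the window. Let $c$ be one of these. It meets $B(x,2W_i(x))$.

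Consider the walk that takes a cheapest path from $x$ to $y$ and then follows $T$ to $r$. Its cost exceeds $d'(x,r)$ by at most $2d'(x,y)$. By Lemma 3.2 with $i+k$, and by (1),
$$2d'(x,y)\le24\lambda^2\kappa^{i+k}\sigma_i(y)=\frac{24\lambda^2}{\Lambda}\,\kappa^{i-k}\tau\le\frac{\varepsilon_i\tau}{4\lambda^3}.$$
Increasing $\xi_c$ by one lowers the cost of the walk by at least $\varepsilon_i\tau/\lambda^3$. It therefore lowers $d'(x,r)$ by at least $3\varepsilon_i\tau/(4\lambda^3)$. This is at least $\gamma_i$, since $\tau\ge\frac23\tau_i(x)$. ∎

**Lemma 3.7.** *Let $K=\Lambda^7/\theta$. With probability at least $1-n^{-3}$, $\;\sum_{i=1}^LN_i(x)\le16KD$.*

*Proof.* For each outcome $\zeta$, fix a cheapest path $\pi_\zeta$ from $x$ to $r$. Let $\ell_\zeta(c)$ be its length in the cell $c$. Let $\mathcal C_j$ be the set of $j$-cells meeting $B(x,2W_j(x))$.

*Step 1: a cheapest path has limited length in these cells.* The cells of $\mathcal C_j$ lie in $B(x,3W_j(x))$. By Lemma 3.2, the part of $\pi_\zeta$ up to its last point in this ball costs at most $24\lambda^2\kappa^jW_j(x)$. The rate on a $j$-cell is at least $\kappa^{j-k}$, so
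$$\sum_{c\in\mathcal C_j}\ell_\zeta(c)\le24\lambda^2\kappa^kW_j(x).$$
The products $\varepsilon_jW_j(x)$ decrease geometrically with ratio $\kappa/\Lambda\le1/2$. Hence for every $i$ and $\zeta$,
$$\sum_{j\ge i}\ \sum_{c\in\mathcal C_j}\varepsilon_j\ell_\zeta(c)\le48\lambda^2\kappa^k\varepsilon_iW_i(x)\le K\gamma_i.\tag{3}$$

*Step 2: few sets of critical cells lead to the same outcome.* Let $\nu=(\nu_1,\dots,\nu_L)$ be a vector of non-negative integers with sum $|\nu|$. Consider the sets $Q$ of cells containing exactly $\nu_j$ of the $j$-cells for each $j$. Let $Z_\nu(\zeta)$ be the number of such sets for which $\zeta-\mathbf 1_Q$ is an outcome in which every cell of $Q$ is critical.

We prove $Z_\nu(\zeta)\le K^{|\nu|}$ by induction on $|\nu|$. The case $\nu=0$ is trivial. Otherwise let $i$ be the least index with $\nu_i>0$. Take a set $Q$ counted by $Z_\nu(\zeta)$, and put $\xi=\zeta-\mathbf 1_Q$.

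Raising just one $i$-cell of $Q$ lowers $d'(x,r)$ by at least $\gamma_i$. So raising all of $Q$ does too. The path $\pi_\zeta$ was available under $\xi$, so its own cost must have fallen by at least $\gamma_i$. That is,
$$\sum_{j\ge i}\ \sum_{c\in Q\cap\mathcal C_j}\varepsilon_j\ell_\zeta(c)\ge\gamma_i.\tag{4}$$

If a $j$-cell $c$ belongs to $Q$, then $Q\setminus\{c\}$ is counted by $Z_{\nu'}(\zeta-\mathbf 1_{\{c\}})$, where $\nu'$ is $\nu$ with $\nu_j$ decreased by one. By induction, each cell belongs to at most $K^{|\nu|-1}$ of the counted sets. Summing (4) over these sets and applying (3) gives
$$\gamma_iZ_\nu(\zeta)\le K^{|\nu|-1}\cdot K\gamma_i,$$
as claimed.

*Step 3: the tail bound.* Raising an unsaturated variable by one divides the probability of an outcome by at most two. Substituting $\zeta=\xi+\mathbf 1_Q$ gives
$$\mathbb E\prod_j\binom{N_j(x)}{\nu_j}\le2^{|\nu|}\sum_\zeta\Pr[\zeta]\,Z_\nu(\zeta)\le(2K)^{|\nu|}.$$
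Let $z=1/(4K)$. Multiplying by $z^{|\nu|}$ and summing over $\nu$ yields
$$\mathbb E\,(1+z)^{\sum_jN_j(x)}\le2^L.$$
Since $\log(1+z)\ge z$, Markov's inequality shows that $\sum_jN_j(x)\le4K(L+3D)\le16KD$ with probability at least $1-2^{-3D}$. ∎

Note that Lemma 3.7 bounds all scales together. Bounding them one at a time would lose a further factor of $L$.

### 3.5 Analysis of the weight.

With probability at least $1-1/n$, the events of Lemmas 3.5 and 3.7 hold for all vertices and all $i$. Assume that they do. These events do not depend on the terminals, so we may now fix any $X\subseteq V\setminus\{r\}$. Write $\mathrm{OPT}=\mathrm{OPT}(X)$.

We charge the weight of $T[X]$ to a walk around the optimal tree.

**Lemma 3.8.** *Give each terminal $y$ a radius $s_y\in(0,\rho(y)]$ and a charge $\omega_y\ge0$. Suppose that for every terminal $x$, the terminals $y$ with $d(x,y)\le s_y$ have total charge at most $A$. Then $\sum_y\omega_ys_y\le2A\cdot\mathrm{OPT}$.*

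*Proof.* Walk around an optimal Steiner tree at unit speed, starting and ending at $r$. This takes time $2\,\mathrm{OPT}$. Let $t_y$ be the time of the first visit to $y$. The interval $I_y=[t_y,t_y+s_y]$ ends before the walk does, because $s_y\le\rho(y)$.

At time $t$, let $x$ be the terminal whose first visit is the most recent. If $t\in I_y$, then $d(x,y)\le s_y$. So the intervals containing $t$ have total charge at most $A$. Integrate over $t$. ∎

**Lemma 3.9.** $w(T[X])=O(D^2\Lambda^{47})\cdot\mathrm{OPT}$.

*Proof.* Add the tree paths of the terminals one at a time. Let $\ell_y$ be the length of the new part of the path of $y$, which is an initial part of that path. The new parts are disjoint except at their ends, and $w(T[X])=\sum_y\ell_y$.

If $\ell_y<W_L(y)$, then $\ell_y\le\rho(y)/n\le\mathrm{OPT}/n$. These terminals contribute at most $\mathrm{OPT}$ in total.

For each remaining terminal, let $i(y)$ be the least $i\ge1$ with $W_i(y)\le\ell_y$. Call the $i(y)$-window of $y$ simply its window. Each window lies in the new part of its path, so the windows overlap in length zero. By the choice of $i(y)$, or by Lemma 3.3 when $i(y)=1$,
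$$\ell_y\le2\Lambda W_{i(y)}(y).\tag{5}$$

*Noisy windows.* Fix a terminal $x$. Consider the terminals $y$ with noisy windows, $i(y)=i$, and $d(x,y)\le\sigma_i(y)$. By Lemma 3.6, each of their windows has length at least $W_i(y)/4\ge W_i(x)/8$ in $i$-cells critical for $x$. Each such cell has length at most $8\theta W_i(x)$. There are therefore at most $64\theta N_i(x)$ such terminals. By Lemma 3.7, the total over all $i$ is at most $1024\Lambda^7D$.

Apply Lemma 3.8, giving charge 1 and radius $\sigma_{i(y)}(y)$ to terminals with noisy windows, and charge 0 to the rest. With (5), we get
$$\sum_{\text{noisy }y}\ell_y\le\frac{2\Lambda^{14}}{\theta}\sum_{\text{noisy }y}\sigma_{i(y)}(y)\le4096\,D^2\Lambda^{47}\cdot\mathrm{OPT}.$$

*Quiet windows.* If $y$ has a quiet window and $j<i(y)-k$, let $\ell_{y,j}$ be the length of the level-$j$ part of the window. In all other cases let $\ell_{y,j}=0$. By (5), a terminal with a quiet window has $\ell_y\le8\Lambda\sum_j\ell_{y,j}$.

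Fix $j$ and a terminal $x$. If $\ell_{y,j}>0$, then by (1) the window of $y$ has length at most $\tau_j(y)$. If also $d(x,y)\le\tau_j(y)$, then $\tau_j(y)$ is within a factor of two of $\tau_j(x)$, and the window lies in $B(x,4\tau_j(x))$. By Lemma 3.4(c), the sum of $\ell_{y,j}/\tau_j(y)$ over these terminals $y$ is $O(\lambda)$.

Lemma 3.8, with radii $\tau_j(y)$ and charges $\ell_{y,j}/\tau_j(y)$, now gives $\sum_y\ell_{y,j}=O(\lambda)\cdot\mathrm{OPT}$. Summing over $j$, quiet windows contribute $O(\Lambda\lambda D)\cdot\mathrm{OPT}$. ∎

Since $\lambda\ge2^{(\log\log n)^{1/3}}$ and $\Lambda=2^{O((\log\log n)^{2/3})}$, Lemmas 3.3 and 3.9 give Theorem 1, once Lemma 3.1 is proved.

**Observation 1:** The tree is a shortest-path tree for $w'$. A network that already routes along shortest paths can adopt it by changing only its link weights.

## 4 Building the Roads

Next we prove Lemma 3.1. We first build sparse roads that lead to a set of centers. We then choose the centers so that few extra links are needed to connect all nearby pairs. The links are replaced by sparse roads recursively.

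Call a finite set of points *$(g,\Delta)$-thin* if every ball of radius $u\ge\Delta$ contains at most $2^{gu/\Delta}$ of them. Here $g\ge3$ is an integer. A set of at most $n^4$ points is $(4D,\Delta)$-thin for every $\Delta$.

Given finitely many *centers* $c$ with *offsets* $s_c\ge0$, let
$$f(y)=\min_c\big(d(y,c)+s_c\big).$$
The *gap* of $c$ at $y$ is $d(y,c)+s_c-f(y)$. A center of gap zero is *best* for $y$. The function $f$ is 1-Lipschitz, so each gap is 2-Lipschitz. Along a shortest path from $y$ to a best center $c$, the function $f$ decreases at unit rate and ends at $s_c$.

### 4.1 Roads to the centers.

**Lemma 4.1.** *Suppose $P$ is $(g,\Delta)$-thin, $f\le\Delta/2$ on $P$, and $\tau\le\Delta/(8g)$. There is a family of roads, and a route from each $p\in P$ to a center $c(p)$, with these properties.*

- *A ball of radius $u$ meets at most $64\cdot8^{u/\tau}$ roads, and every road lies on one of the routes.*
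- *The route of $p$ has price at most $3g\tau$ and ride length at most $f(p)+3g\tau$.*
- *The gap of $c(p)$ at $p$ is at most $6g\tau$.*

*Proof.* We move *tokens* toward the centers. Each token carries a set of points of $P$, and its *mass* is the size of that set. The route of $p$ consists of the moves of the tokens that carry it.

The steps are numbered $t=\lfloor\Delta/(2\tau)\rfloor,\dots,1,0$. During step $t$, all tokens are at points with $f\in[t\tau,(t+1)\tau)$. The step has three parts.

1. Create a token of mass one at each $p\in P$ with $f(p)$ in this interval.
2. While some ball of radius $h\tau$, for an integer $h\ge1$, contains at least $4^h$ tokens, do the following. If its heaviest token has at least $2^h$ times the mass of its lightest, the lightest jumps to the heaviest and merges with it. Otherwise all its tokens jump to one of them and merge.
3. Each token chooses a best center. If that center is within distance $\tau$, the token jumps there and stops. Otherwise it rides a distance $\tau$ toward the center along a shortest path, and this path becomes a road.

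Part 2 ends because each merge reduces the number of tokens. Every token has stopped by the end of step 0.

A jump in part 2 has price at most $2h\tau$, and it multiplies the mass of the jumping token by at least $2^h$. In the second case this holds because the total mass is at least $4^h$ times the lightest, and so at least $2^h$ times the heaviest. Thus a point carried by a token of mass $\mu$ has paid at most $2\tau\log\mu$ in part 2.

Rides decrease $f$ at unit rate, and a jump increases $f$ by at most its length. So a route from $p$ to a point $y$, with price $\Pi$, has ride length at most $f(p)-f(y)+\Pi$. Hence
$$d(p,y)\le f(p)-f(y)+2\Pi.\tag{6}$$

All $\mu$ points carried by a moving token are therefore within distance $\Delta/2+(\Delta/2g)\log\mu$ of it. If $\log\mu>g$, then both this radius and $\Delta$ are less than $(\Delta/g)\log\mu$, and thinness gives $\mu<\mu$. So $\log\mu\le g$.

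Including the last jump, every route has price at most $3g\tau$. The bound on ride length follows. The bound on the gap follows from (6) with $y=c(p)$, where $f(y)=s_{c(p)}$.

Finally, let $v=u/\tau$. A road meeting $B(y,u)$ starts within distance $u+\tau$ of $y$. As $f$ is 1-Lipschitz, such roads arise in at most $2v+4$ steps. In each of these steps, part 2 leaves fewer than $4^{\lceil v\rceil+1}\le16\cdot4^v$ tokens within that distance. The total is at most $(2v+4)\cdot16\cdot4^v\le64\cdot8^v$. ∎

The condition in part 2 can be tested edge by edge, since the distance to a token is piecewise linear along an edge. So the construction takes time polynomial in the input size and $\Delta/\tau$.

*Proof of Lemma 3.1(b).* Take as centers the finitely many points with $\rho=R$, all with offset zero. On the annulus, $f=\rho-R$. Apply Lemma 4.1 with $g=4D$ and $\Delta=2R$, noting that $3g\tau\le\eta R$. A token only rides toward a nearest center, or jumps to a token or a center. It therefore never leaves the annulus. ∎

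### 4.2 Choosing the offsets.

We use the local lemma in the following form [18]. Suppose finitely many events are determined by independent random variables. Suppose each has probability at most $q$ and shares variables with at most $1/(eq)$ events, itself included. Then some outcome avoids all the events, and resampling finds one in an expected polynomial number of steps.

**Lemma 4.2.** *Let $P$ be $(g,\Delta)$-thin, and take every point of $P$ as a center. There are offsets in $[0,\Delta/8]$ such that, for every $p\in P$ and $u\ge0$, at most $12g\,2^{24gu/\Delta}$ centers have gap at most $u$ at $p$.*

*Proof.* Let $b=\Delta/(24g)$. Draw independent integers $\chi_c\ge0$ with $\Pr[\chi_c\ge t]=2^{-t}$, and set $s_c=b(3g-\chi_c)$.

Fix $p$ and an integer $h\ge0$. Consider the values $d(p,c)+s_c$ for the centers in $B(p,\Delta/4)$. Let $M_h$ be the number of these values within $hb$ of the smallest. We claim that
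$$\Pr[M_h>t]\le(1-2^{-h-1})^t.$$

We may assume there are more than $t$ values. Condition on which $t$ centers have the smallest values, breaking ties by a fixed order, and on the variables of all other centers. This conditions each of the $t$ variables only to reach some threshold. Independently, each exceeds its threshold by at least $h+1$ with probability $2^{-h-1}$. If one does, its value is more than $hb$ below all values outside the $t$ smallest, and so $M_h\le t$. This proves the claim.

Call $p$ *bad* if $\chi_p>3g$, or if $M_h>6g\,2^h$ for some $0\le h\le3g$. This event has probability at most $(3g+2)2^{-3g}\le2^{-g}/e$. It shares variables only with the events of points in $B(p,\Delta/2)$, and there are at most $2^g$ of those. So there is an outcome with no bad point.

In that outcome all offsets lie in $[0,\Delta/8]$, and hence $f(p)\le\Delta/8$. If $u\le\Delta/8$, every center of gap at most $u$ lies in $B(p,\Delta/4)$, and we use the bound on $M_h$ with $h=\lceil u/b\rceil$. If $u>\Delta/8$, these centers lie in $B(p,8u)$, and we use thinness. ∎

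### 4.3 Roads between all nearby pairs.

One round of the recursion is as follows. It is given a $(g,\Delta)$-thin set $P$ with $6g\tau\le\delta$, where $\delta=\Delta/\lambda$.

Choose offsets by Lemma 4.2, and roads and routes by Lemma 4.1. For each pair of distinct centers $\{c,c'\}$, check whether some $q,q'\in P$ satisfy $c(q)=c$, $c(q')=c'$ and $d(q,q')\le\delta$. If so, choose one such pair $q,q'$, and call a shortest path between them the *link* of $\{c,c'\}$. Cut each link into $\lambda$ equal parts, and let $P'$ be the set of endpoints of the parts.

**Lemma 4.3.** *The round has the following properties.*

*(a) Any $p,p'\in P$ with $d(p,p')\le\delta$ are joined by a route using the roads and at most one link. Its price is at most $12g\tau$, and its ride length outside the link is at most $\lambda\delta$.*

*(b) A ball of radius $u$ meets at most $144g^2\,2^{240g(u+\delta)/\Delta}$ links.*

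*(c) The set $P'$ is $(g',\delta)$-thin, where $g'=\lfloor500(g/\lambda+m)\rfloor$.*

*Proof.* (a) If $c(p)=c(p')$, travel through that center. Otherwise the pair $\{c(p),c(p')\}$ has a link $qq'$, and we travel
$$p\to c(p)\to q\to q'\to c(p')\to p'.$$
Apart from the link, this uses four routes of Lemma 4.1, some of them reversed. Each has price at most $3g\tau$ and ride length at most $\Delta/8+3g\tau\le\Delta/4$.

(b) The endpoints of the links meeting the ball are within $2(u+\delta)$ of one another. Fix one of them, $q_0$. For any such endpoint $q$, the gap of $c(q)$ at $q_0$ is at most $6g\tau+4(u+\delta)\le5(u+\delta)$. By Lemma 4.2, at most $12g\,2^{120g(u+\delta)/\Delta}$ centers arise in this way. Each pair of them has at most one link.

(c) By (b), a ball of radius $u\ge\delta$ contains at most
$$144(\lambda+1)g^2\,2^{(480g/\lambda)(u/\delta)}$$
points of $P'$. Since $\log g\le g/\lambda+m$, the logarithm of this number is at most $(482g/\lambda+3m+9)\,u/\delta\le g'u/\delta$. ∎

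Each round thus divides the length scale by $\lambda$, and divides $g$ by nearly as much.

*Proof of Lemma 3.1(a).* Let $P_0=P$, $g_0=4D$, $\delta_j=R/\lambda^j$ and $\Delta_j=\lambda\delta_j$. Round $j$ takes the $(g_j,\Delta_j)$-thin set $P_j$ and produces $P_{j+1}=P_j'$ and $g_{j+1}=g_j'$. By induction,
$$g_j\le(500/\lambda)^jg_0+1000m.$$

The last round is round $J$, where $J$ is the least integer with $(\lambda/500)^J\ge g_0$. Then
$$J\le2m^2,\qquad 500^J\le\Lambda^{18},\qquad \lambda^J\le\lambda\Lambda^{18}g_0,\qquad g_J\le1+1000m.$$
For every $j\le J$ it follows that
$$\frac{12g_j\tau}{\delta_j}=12\theta\lambda^jg_j\le12\theta\Lambda^{18}g_0(1+1000m\lambda)\le\frac{\eta}{J+1}.\tag{7}$$
In particular, $6g_j\tau\le\delta_j$, as each round requires.

The final family consists of the roads of all rounds, together with the links of round $J$.

*Sparsity.* We have $240g_J/\lambda\le1$, and (7) gives $240g_J/\Delta_J\le3/\tau$. By Lemmas 4.1 and 4.3(b), a ball of radius $u$ meets at most
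$$\big(64(J+1)+288g_J^2\big)\,8^{u/\tau}\le\lambda\,8^{u/\tau}$$
members of the family.

*Routes.* We claim that any two points of $P_j$ within distance $\delta_j$ are joined by a route with
$$\text{ride length}\le\big((J-j+1)\lambda+1\big)\delta_j,\qquad \text{price}\le\frac{J-j+1}{J+1}\,\eta\delta_j.$$
For $j=J$, this follows from Lemma 4.3(a) and (7). For $j<J$, take the route of Lemma 4.3(a). Each of the $\lambda$ parts of its link joins two points of $P_{j+1}$ within distance $\delta_j/\lambda$. Replace each part by the route given by downward induction. This proves the claim. At $j=0$ the ride length is at most $\lambda^2R$ and the price is at most $\eta R$.

*Location and running time.* Each point of $P_{j+1}$ is within $\delta_j$ of $P_j$. The roads and links of round $j$ are within $\Delta_j\le\lambda R$ of $P_j$. So the whole family lies within $(\lambda+2)R\le\lambda^2R$ of $P$.

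Lemma 4.3(c) also gives $|P_{j+1}|\le2^{g_{j+1}}|P_j|$. Since $\sum_jg_j=O(D)$, all the sets have polynomial size. ∎

This completes the proof of Theorem 1.

## 5 Concave Costs

Finally we prove Theorem 2. We reduce to the cost functions $\min(z,M)$, as in [10], and then sample the demands, as in [13].

Let $T$ be $(\alpha,\beta)$-universal, and let $b_v\ge0$ be the demand of vertex $v$. Let $y_e$ be the flow on edge $e$ when all demands are routed along $T$. Take any competing routing, which sends amounts $z_\pi$ along simple paths $\pi$ to the root. Let $z_e$ be its total flow on $e$.

Fix $M>0$. Select each path $\pi$ independently with probability $1-\exp(-z_\pi/M)$, and let $X$ be the set of starting vertices of the selected paths. Each vertex $v$ then belongs to $X$ independently with probability $1-\exp(-b_v/M)$.

The selected paths join $X$ to the root, so their union weighs at least $\mathrm{OPT}(X)$. Taking expectations in the weight requirement gives
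$$\sum_ew(e)\big(1-\exp(-y_e/M)\big)\le\beta\sum_ew(e)\big(1-\exp(-z_e/M)\big).$$
For $s\ge0$ we have $\frac12\min(s,1)\le1-\exp(-s)\le\min(s,1)$. Therefore
$$\sum_ew(e)\min(y_e,M)\le2\beta\sum_ew(e)\min(z_e,M).$$

On the finitely many values $y_e$ and $z_e$, the function $F$ agrees with a non-negative combination of functions $\min(\cdot,M)$. Hence routing along $T$ costs at most $2\beta$ times as much as the competing routing. This proves Theorem 2. ∎

## 6 Conclusions

Every rooted graph has one spanning tree that nearly preserves distances from the root and approximates every Steiner tree within a factor of $\log^{2+o(1)}n$. Up to lower-order factors, the best known ratio no longer depends on whether the tree must use the edges of a given graph. Any smaller exponent would also improve the bound of [12] for complete metric graphs. We have not proved a lower bound.

Three questions remain.

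- Can the factor $2^{O((\log\log n)^{2/3})}$ be removed? It comes from the recursion of Section 4.3 and from the gaps between the scales and between their rates.
- For fixed $\alpha>1$, can the tree also weigh only a constant times the minimum spanning tree, as a LAST does? Our bound for $X=V$ is no better than our bound for other sets.
- Can one set of weights serve all roots at once? The roads of Lemma 3.1(a) do not depend on the root, but the way we combine their scales does.
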